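# Which Pairs of Functions are Most Informative at Small Hamming Distortion?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two encoders separately describe a uniform binary string and a noisy copy of it. A decoder must reproduce both strings with prescribed bit error rates. We determine the rate region of this problem exactly, for every noise level and all error rates below an explicit threshold. We also prove that the Berger–Tung inner bound is the exact rate region, at small Hamming distortions, for every strictly positive finite source with no two equivalent symbols. Large distortions are not settled here.

## I. Introduction

Our purpose is to prove the theorem below and its analogue for general sources. Write $H(\cdot)$ for binary entropy and $p*q=p(1-q)+q(1-p)$. Define $\delta(R)\in[0,1/2]$ by $H(\delta(R))=\max\{1-R,0\}$.

**Theorem 1.** *Let $X^n$ be uniform on $\{0,1\}^n$, and form $Y^n$ by flipping each bit independently with probability $\alpha\in(0,1/2)$. Let $D_1,D_2<\alpha^5/144$. Descriptions $b(X^n)$ and $b'(Y^n)$ of rates $R_1,R_2\ge0$ can asymptotically achieve bit error rates $D_1$ for $X^n$ and $D_2$ for $Y^n$ if and only if*

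$$R_1\ge H(\alpha*D_1*\delta(R_2))-H(D_1),\tag{1}$$

$$R_2\ge H(\alpha*D_2*\delta(R_1))-H(D_2),\tag{2}$$

$$R_1+R_2\ge 1+H(\alpha*D_1*D_2)-H(D_1)-H(D_2).\tag{3}$$

Thus, nothing beats quantizing the two strings independently and then binning the results.

Kumar and Courtade [1] asked which one-bit function of a string says the most about a noisy copy. They also asked for the largest value of $I(b(X^n);b'(Y^n))$. Both questions have since been answered, the second in [2] and the first in [3]–[6].

For functions with linearly many output bits, the first question is answered by Mrs. Gerber's lemma [7], [8]. The answer has a coding interpretation: $b'(Y^n)$ saves $I(b'(Y^n);X^n)$ bits in an *exact* description of $X^n$ [9]. Once a small fraction of errors is tolerated, two functions must be optimized together. This is the lossy helper problem of Berger *et al.* [10], and (1) solves it at every helper rate. Our converse bounds concern $H(b|b')$ and $H(b,b')$, so they can also be read as sharp upper bounds on $I(b(X^n);b'(Y^n))$ for functions of given entropy and accuracy.

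Asking for both strings gives the multiterminal source coding problem of Berger and Tung [11]. Its solution is known in the following cases:

- one or both sources are reproduced exactly [12]–[14];
- the sources are Gaussian and the distortion is quadratic [15], [16];
- the distortion is logarithmic loss [17].

For smooth real sources, the Berger–Tung bound is asymptotically tight as the quadratic distortions vanish [18]. It is not tight in general [19]. To our knowledge, no exact region was known for dependent, strictly positive discrete sources when both Hamming distortions are small and positive.

The closest work in method is the outer bound of Wagner and Anantharam [20]. From it we take the device of conditioning on a hidden sequence that makes the sources independent. The new step is to retain a divergence remainder in that bound. We show that the remainder measures how far the joint decoder is from a pair of *local* decoders. At small distortion it outweighs anything gained by correlating the two reconstruction errors.

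Section II states the results, Section III proves them, and Section IV lists what remains.

## II. Results and Implications

Let $(X_i,Y_i)$ be i.i.d. with law $P$ on a finite set $\mathcal X\times\mathcal Y$.

**Definition 1.** A *code* consists of $U=b(X^n)$, $V=b'(Y^n)$ and estimates $\hat X^n,\hat Y^n$ computed from $(U,V)$. Its *distortions* are $\frac1n\sum_i\Pr\{\hat X_i\ne X_i\}$ and $\frac1n\sum_i\Pr\{\hat Y_i\ne Y_i\}$. A rate pair belongs to $\mathcal R(D_1,D_2)$ if, for every $\epsilon>0$, some code has $H(U)\le n(R_1+\epsilon)$, $H(V)\le n(R_2+\epsilon)$ and distortions at most $D_1+\epsilon$, $D_2+\epsilon$.

**Definition 2.** Given *test channels* $w_1(\hat x|x)$ and $w_2(\hat y|y)$, let $P^*=P\,w_1w_2$, and write $I^*$ for information under $P^*$. The set $\mathcal R_{BT}(D_1,D_2)$ is the closed convex hull of the rate pairs satisfying

$$R_1\ge I^*(X;\hat X|\hat Y),\quad R_2\ge I^*(Y;\hat Y|\hat X),\quad R_1+R_2\ge I^*(X,Y;\hat X,\hat Y)\tag{4}$$

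for some test channels with $P^*(\hat X\ne X)\le D_1$ and $P^*(\hat Y\ne Y)\le D_2$.

The Berger–Tung theorem [11] states that $\mathcal R_{BT}\subseteq\mathcal R$. It holds even with fixed-length descriptions.

### A. Two Inequalities for the Binary Source

For the source of Theorem 1, the converse splits into two parts.

**Theorem 2.** *Suppose that either $\max_jD_j\le\alpha^3/32$ or $\min_j(1-2D_j)\ge20(1-2\alpha)$. Every code with distortions at most $D_1,D_2$ satisfies*

$$H(U,V)\ge n\,[1+H(\alpha*D_1*D_2)-H(D_1)-H(D_2)].$$

**Theorem 3.** *If a code has $H(V)\le nR_2$ and reproduces $X^n$ with distortion at most $D_1\le\alpha^5/144$, then*

$$H(U|V)\ge n\,[H(\alpha*D_1*\delta(R_2))-H(D_1)].$$

Theorem 3 places no requirement on $\hat Y^n$.

These theorems give the necessity of (1)–(3). For sufficiency, use binary symmetric test channels in (4).

- If $\delta(R_2)\le D_2$, take crossover probabilities $D_1$ and $\delta(R_2)$, and use (1).
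- If $\delta(R_1)\le D_1$, argue symmetrically.
- Otherwise $R_j<1-H(D_j)$ for both $j$. Then (3) implies all of (4) for crossover probabilities $D_1,D_2$.

Hence Theorem 1 follows from Theorems 2 and 3.

**Remark 1.** Some restriction on the distortions is necessary. When $D_2=0$, the bound in Theorem 2 fails just above the time-sharing threshold $d_c(\alpha)$ of Wyner and Ziv [13]. One has $d_c\sim\alpha^2/e$ as $\alpha\to0$, and $1-2d_c\sim2(1-2\alpha)$ as $\alpha\to1/2$. So neither the exponent 3 nor the constant 20 can be lowered below 2. For weakly correlated strings, Theorem 2 covers nearly all distortions.

### B. General Sources

Call $P$ *regular* if it is strictly positive, the laws $P_{X|Y=y}$ are distinct, and the laws $P_{Y|X=x}$ are distinct. On alphabets of size at least two, almost every $P$ is regular.

**Theorem 4.** *For every regular $P$ there is $D_0>0$ such that*

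$$\mathcal R(D_1,D_2)=\mathcal R_{BT}(D_1,D_2)\qquad\text{whenever }D_1,D_2<D_0.$$

The proof never identifies the optimal test channels. It extracts test channels from an arbitrary code and shows that running them independently does at least as well.

## III. Proofs

Logarithms are natural from now on, and $d(\cdot\|\cdot)$ denotes binary divergence. We use the elementary bounds

$$d(p\|q)\ge\frac{(p-q)^2}{2\max\{p,q\}},\qquad d(p\|q)\ge p\ln\frac{p}{eq}.\tag{5}$$

### A. An Outer Bound with a Remainder

Choose a finite random variable $W$ such that $X-W-Y$ is a Markov chain, and extend the source to i.i.d. triples $(X_i,W_i,Y_i)$. Let $J$ be an independent uniform index, and put

$$T=(J,W^{J-1}),\qquad Q=(J,(W_i)_{i\ne J}),\qquad O=(U,V,T).$$

We drop the subscript $J$ from $X_J,W_J,Y_J,\hat X_J,\hat Y_J$. Given $Q$, the other coordinates of $X^n$ are independent of those of $Y^n$. The joint law therefore factors as

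$$P_Q\;P_{XWY}\;P_{U|X,Q}\;P_{V|Y,Q}.\tag{6}$$

The estimates are functions of $O$. For use in Section III-D, we allow $\hat Y$ to be any function of $(O,Y)$.

Fix test channels for which $w_1(\hat X|X)$ and $w_2(\hat Y|Y)$ are almost surely positive, and extend $P^*$ to $P_{XWY}w_1w_2$. Let $K=P^*_{\hat X|Y}$ and $\nu=P_{Y|V,T}$. Define the remainders

$$\Lambda_1=\mathbb E\,D\big(P_{X|U,W,Q}\,\big\|\,P^*_{X|\hat X,W}\big),\qquad \Lambda_2=\mathbb E\,D\big(P_{Y|U,V,W,Q,\hat Y}\,\big\|\,P^*_{Y|\hat Y,W}\big).$$

When $\hat Y$ is a function of $O$, these definitions are symmetric, by (6).

**Lemma 1.** *Every code satisfies*

$$\tfrac1nH(U,V)\ge\mathbb E\ln\frac{w_1(\hat X|X)\,w_2(\hat Y|Y)}{P^*(\hat X,\hat Y)}+\Lambda_1+\Lambda_2-H(\hat Y|O),\tag{7}$$

$$\tfrac1nH(U|V)\ge\mathbb E\ln\frac{w_1(\hat X|X)}{(\nu K)(\hat X)}+\Lambda_1,\tag{8}$$

$$\tfrac1nH(V)\ge I(V;W|T)+I(V;Y|W,Q).\tag{9}$$

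*Proof.* Since $U$ and $V$ are independent given $W^n$,

$$H(V)=I(V;W^n)+I(V;Y^n|W^n),\qquad H(U|V)=I(U;W^n|V)+I(U;X^n|W^n).$$

Apply the chain rule to the first terms. In the second terms, use that the source letters are independent given $W^n$. This gives (9) and

$$\tfrac1nH(U|V)\ge I(U;W|V,T)+I(U;X|W,Q).$$

Adding the two bounds gives

$$\tfrac1nH(U,V)\ge I(O;W)+I(U;X|W,Q)+I(V;Y|W,Q).$$

By (6), $P_{X|U,W,Q}$ is also the law of $X$ given $(U,V,W,Q)$, and similarly for $Y$. Hence

$$I(U;X|W,Q)=\mathbb E\ln\frac{w_1(\hat X|X)}{P^*(\hat X|W)}+\Lambda_1,$$

$$I(V;Y|W,Q)+H(\hat Y|U,V,W,Q)=\mathbb E\ln\frac{w_2(\hat Y|Y)}{P^*(\hat Y|W)}+\Lambda_2.$$

Nonnegativity of divergence gives

$$I(O,\hat Y;W)\ge\mathbb E\ln\frac{P^*(\hat X|W)P^*(\hat Y|W)}{P^*(\hat X,\hat Y)},\qquad I(U;W|V,T)\ge\mathbb E\ln\frac{P^*(\hat X|W)}{(\nu K)(\hat X)}.$$

Combine these with $I(\hat Y;W|O)+H(\hat Y|U,V,W,Q)\le H(\hat Y|O)$. ∎

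### B. Proof of Theorem 2

In this subsection and the next, bits take values $\pm1$. Set

$$\rho=1-2\alpha,\qquad \tau=\sqrt\rho,\qquad \beta=\tfrac{1-\tau}2,\qquad L=\ln\tfrac{1-\alpha}\alpha=2\operatorname{artanh}\rho.$$

Let $W$ be a uniform bit from which $X$ and $Y$ arise by independent flips of probability $\beta$. Note that $\alpha/2\le\beta\le1/2$.

By data processing, the bounds in Theorems 2 and 3 are nonincreasing in the distortions. We may therefore take $D_1,D_2$ to be the actual distortions. Let $w_j$ be binary symmetric with crossover probability $D_j$, and put $a_j=1-2D_j$. When only $X$ is involved, we omit the subscript 1 from $a_1$ and $D_1$.

A *local decoder* is a $\pm1$-valued function $S$ of $(U,Q,X)$. Write $s=\mathbb E[S|X,Q]$ and $\mathbb E[X|U,Q,S]=S(1-2\tilde p)$. Since $X$ is uniform and independent of $Q$,

$$s=\mathbb E[S|Q]+X\,\mathbb E[1-2\tilde p\,|\,Q],\qquad \mathbb E[S(1-2\tilde p)\,|\,Q]=0.$$

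The second identity gives $\mathbb E[S|Q]=\frac2a\mathbb E[S(\tilde p-D)|Q]$. Therefore

$$\mathbb E(s-aX)^2\le4(1+a^{-2})\,\mathbb E(\tilde p-D)^2.\tag{10}$$

**Lemma 2.** *Let $0<p_0\le\alpha/8$ and $D\le\alpha^2p_0/4$. There is a local decoder $S$ such that, for every random variable $k$ with $|k|\le L/2$ and every constant $t\in[0,L/2]$,*

$$\mathbb E[(\hat X-S)(k-tX)]+\frac{\mathbb E(s-aX)^2}{50p_0}\le\Lambda_1.$$

*Proof.* If $D=0$, take $S=X$. Otherwise, let $\sigma$ be a most likely value of $X$ given $(U,Q)$, and let $p\le1/2$ be its conditional error probability. Put $S=\sigma$ if $p\le p_0$, and $S=X$ if $p>p_0$. Then $\tilde p=p\,\mathbf 1\{p\le p_0\}$.

Condition on $(U,V,W,Q)$. Let $\pi$ be the conditional probability that $X\ne\hat X$, and let $\pi^*$ be this probability under $P^*_{X|\hat X,W}$. Thus $\Lambda_1=\mathbb E\,d(\pi\|\pi^*)$. Put $\hat p=p$ if $\hat X=\sigma$, and $\hat p=1-p$ otherwise. With $o(x)=x/(1-x)$, Bayes' rule gives

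$$o(\pi)=\omega\,o(\hat p),\qquad o(\pi^*)=\omega\,o(D),\qquad \omega=o(\beta)^{W\hat X}\in[\alpha/2,\,2/\alpha].\tag{11}$$

We claim that

$$d(\pi\|\pi^*)\ge2L\Pr\{S=X\ne\hat X\,|\,U,V,W,Q\}+\frac{(\tilde p-D)^2}{6\beta p_0}\mathbf 1\{W\ne\sigma\}.\tag{12}$$

*Case 1: $p\le p_0$ and $\hat X=\sigma$.* The probability in (12) is zero, so we may assume $W\ne\sigma$. Then $\pi=\phi(p)$ and $\pi^*=\phi(D)$, where $\phi(x)=x(1-\beta)/(x*\beta)$. Both are at most $\phi(p_0)$, and

$$|\pi-\pi^*|=\frac{\beta(1-\beta)|p-D|}{(p*\beta)(D*\beta)}.$$

Use (5), together with $p_0\le\beta/4$ and $D\le\beta/64$, to get

$$d(\pi\|\pi^*)\ge\frac{\beta^2(1-\beta)(p-D)^2}{2p_0\,(p_0*\beta)(D*\beta)^2}\ge\frac{(p-D)^2}{6\beta p_0}.$$

*Case 2: $p>p_0$ or $\hat X\ne\sigma$.* The probability in (12) equals $\pi$, and $\hat p\ge p_0$. Since $\omega\,o(p_0)\le4/15$, (11) gives

$$\pi\ge\tfrac{15}{19}\,\omega\,o(p_0),\qquad \frac\pi{\pi^*}\ge\frac{15}{19}\cdot\frac{p_0}D\ge\frac{60}{19\alpha^2}.$$

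By (5), $d(\pi\|\pi^*)\ge2L\pi+\pi/7$. It remains to check that $\pi/7$ covers the last term of (12).

- If $p\le p_0$, then $\pi\ge15/19$ by (11), while that term is at most $1/24$.
- If $p>p_0$, then $\pi/7\ge\alpha p_0/18$, while that term is at most $\alpha^3p_0/48$.

This proves (12).

The event $\{\hat X=X\ne S\}$ can occur only when $p\le p_0$ and $\hat X\ne\sigma$. Its conditional probability is then $1-\pi\le\pi$, so it is no more likely than $\{S=X\ne\hat X\}$. On these two events, $(\hat X-S)(k-tX)$ is at most $L-2t$ and $L+2t$, respectively. Consequently,

$$\mathbb E[(\hat X-S)(k-tX)]\le2L\Pr\{S=X\ne\hat X\}.$$

Now average (12), using $\Pr\{W\ne\sigma|U,Q\}\ge\beta$. Since $D\le1/256$, we have $24(1+a^{-2})\le50$, and (10) completes the proof. ∎

*Proof of Theorem 2.* Let $\kappa=\operatorname{artanh}(\rho a_1a_2)\le L/2$. Up to an additive constant, $\ln P^*(\hat x,\hat y)=\kappa\hat x\hat y$. So (7) reads

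$$\tfrac1nH(U,V)\ge I^*(X,Y;\hat X,\hat Y)+\Lambda_1+\Lambda_2-\kappa\Gamma,\qquad \Gamma=\mathbb E[\hat X\hat Y]-\rho a_1a_2.$$

The first term is the desired bound. We must show that $\kappa\Gamma\le\Lambda_1+\Lambda_2$.

Let $S_1,S_2$ be local decoders for $X$ and $Y$. By (6), $\mathbb E[S_1S_2]=\mathbb E[s_1s_2]$, $\mathbb E[s_1Y]=\rho\,\mathbb E[S_1X]$ and $\mathbb E[s_2X]=\rho\,\mathbb E[S_2Y]$. Hence

$$\Gamma=\mathbb E[(\hat X-S_1)(\hat Y-\rho a_2X)]+\mathbb E[(\hat Y-S_2)(S_1-\rho a_1Y)]+\mathbb E[(s_1-a_1X)(s_2-a_2Y)].\tag{13}$$

Suppose first that $D_j\le\alpha^3/32$. Apply Lemma 2 on both sides with $p_0=\alpha/8$. After multiplication by $\kappa$, the first two terms of (13) have the form treated there. The third becomes at most

$$\tfrac L4\big[\mathbb E(s_1-a_1X)^2+\mathbb E(s_2-a_2Y)^2\big].$$

Since $\alpha L\le1/e$, we have $L/4\le1/(50p_0)$, and the claim follows.

Suppose instead that $a_j\ge20\rho$, so that $\rho\le1/20$. In the notation of the proof of Lemma 2, take $S_1=\sigma$ and $e_1=4\,\mathbb E(\hat p-D_1)^2$. Define $S_2,e_2$ likewise. By (11), $|\pi-\pi^*|\ge o(\beta)|\hat p-D_1|$, so Pinsker's inequality gives

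$$\Lambda_j\ge o(\beta)^2e_j/2\ge e_j/5.$$

We have $\Pr\{S_1\ne\hat X\}\le e_1/a_1^2$. Since $|p-D_1|\le|\hat p-D_1|$, (10) gives $\mathbb E(s_1-a_1X)^2\le2e_1/a_1^2$. The same bounds hold for $Y$. As $\kappa\le1.01\rho a_1a_2$, (13) yields

$$\kappa\Gamma\le1.01\rho\sum_j\Big(\frac{2.1}{a_j}+1\Big)e_j\le0.16(e_1+e_2)\le\Lambda_1+\Lambda_2.\qquad∎$$

### C. Proof of Theorem 3

Let $\psi(x)=d(\frac{1+x}2\|\frac12)$ and

$$g(x)=\psi(\sqrt x)=\sum_{j\ge1}c_jx^j,\qquad c_j=\frac1{2j(2j-1)}.$$

We use the following form of the argument behind Mrs. Gerber's lemma. Suppose $\varphi(x)=\sum_{j\ge1}\varphi_jx^j$, where the ratios $\varphi_j/c_j$ are nonnegative and nonincreasing. Then $\varphi\circ g^{-1}$ is nondecreasing and concave. Indeed, $\varphi'/g'$ averages these ratios with weights proportional to $jc_jx^{j-1}$, and the weights shift toward larger $j$ as $x$ grows.

Put

$$r=\rho a,\qquad m=\mathbb E[Y|V,T],\qquad k=\operatorname{artanh}(rm),\qquad F=\mathbb E[k|Y,Q]-Y\,\mathbb E[Yk].$$

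**Lemma 3.** *There is $z\in[0,1]$ with $g(z)\le H(V)/n$ and*

$$\mathbb E\,\psi(rm)+\tfrac38\alpha^3\,\mathbb EF^2\le g(r^2z).$$

*Proof.* Let $M=\mathbb E[Y|V,Q]$, so that $m=\mathbb E[M|V,T]$. The function $\rho\psi(x)-\psi(\tau x)$ is convex. Hence (9) gives

$$\tfrac1nH(V)\ge\mathbb E[\psi(\tau m)+\psi(M)-\psi(\tau M)]\ge\rho\,\mathbb E\psi(m)+(1-\rho)\,\mathbb E\psi(M).$$

Define $z$ by setting $g(z)$ equal to the right side. Write $\xi=\mathbb Em^2$, $u=\operatorname{Var}(m^2)$ and $v=\mathbb E(M-m)^2$.

First take $\varphi(x)=x+x^2/6$, whose ratios are $2,2,0,\dots$. Jensen's inequality gives $\varphi(z)\ge\varphi(\xi)+u/6+2\alpha v$. Since $\varphi'\le4/3$,

$$u/6+2\alpha v\le\tfrac43(z-\xi).\tag{14}$$

Next take $\varphi(x)=g(r^2x)-r^2(1-r^2)x/2$, whose ratios are $r^4,r^4,r^6,\dots$. Since $\mathbb E\,g(m^2)\le g(z)$,

$$\mathbb E\,\psi(rm)\le g(r^2z)-\tfrac12r^2(1-r^2)(z-\xi).\tag{15}$$

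It remains to bound $F$. The map $\Pi Z=\mathbb E[Z|Y,Q]-Y\mathbb E[YZ]$ is an orthogonal projection, and $F=\Pi k$. Moreover,

$$\Pi m=\mathbb E[m-M|Q]+Y\,\mathbb E[m(M-m)|Q]+Y\,\mathbb E[m^2-\xi|Q],$$

so $\|\Pi m\|_2\le\sqrt{2v}+\sqrt u$.

Write $k=m\,\theta(m^2)$, where $\theta(x)=\sum_{j\ge1}r^{2j-1}x^{j-1}/(2j-1)$. Then $\theta(1)\le r/\sqrt{1-r^2}$ and $\theta(1)+\theta'(1)\le r/(1-r^2)$. Splitting $k=\theta(\xi)m+(\theta(m^2)-\theta(\xi))m$ gives

$$\|F\|_2\le\frac{r\sqrt{2v}}{\sqrt{1-r^2}}+\frac{r\sqrt u}{1-r^2}.$$

By Cauchy–Schwarz, (14) and $1-r^2\ge2\alpha$,

$$\mathbb EF^2\le\Big[\frac{r^2}{\alpha(1-r^2)}+\frac{6r^2}{(1-r^2)^2}\Big]\Big(2\alpha v+\frac u6\Big)\le\frac{4r^2(1-r^2)(z-\xi)}{3\alpha^3}.$$

Together with (15), this proves the lemma. ∎

*Proof of Theorem 3.* Put $t=\rho\,\mathbb E[mk]=\rho\,\mathbb E[Yk]\in[0,L/2]$. We have $(\nu K)(\hat x)=(1+rm\hat x)/2$ and

$$\ln(1+rm\hat x)=\psi(rm)+(\hat x-rm)k.$$

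Since $\mathbb E[X\hat X]=a$, (8) becomes

$$\tfrac1nH(U|V)\ge\psi(a)-\mathbb E\,\psi(rm)+\Lambda_1-\mathbb E[\hat X(k-tX)].$$

Take $S$ from Lemma 2 with $p_0=\alpha^3/36$. By (6) and $\mathbb E[XF]=\rho\,\mathbb E[YF]=0$,

$$\mathbb E[S(k-tX)]=\mathbb E[(s-aX)F]\le\frac{\mathbb E(s-aX)^2}{50p_0}+\frac{25}2p_0\,\mathbb EF^2.$$

Since $25p_0/2\le3\alpha^3/8$, Lemmas 2 and 3 give

$$\tfrac1nH(U|V)\ge\psi(a)-\psi(\rho a\sqrt z).$$

Finally, $\sqrt z\le1-2\delta(R_2)$. Converting to bits proves the theorem. ∎

### D. Proof of Theorem 4

Here $c,C>0$ denote constants depending only on $P$, and $\|\cdot\|$ is the $\ell^1$ norm. We start with a distribution-dependent Pinsker inequality of the kind studied in [21].

**Lemma 4.** *Suppose $\pi^*$ gives mass at least $1-\eta$ to one point, and let $x=\|\pi-\pi^*\|$. Then $D(\pi\|\pi^*)\ge cx^2/(x+\eta)$. If $\eta\le e^{-4}$, then also $D(\pi\|\pi^*)\ge cx^2\ln(1/\eta)$.*

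*Proof.* Some set avoiding that point has masses $p$ under $\pi$ and $q\le\eta$ under $\pi^*$, with $|p-q|=x/2$. The first bound in (5) proves the first claim. It also proves the second when $p\le\sqrt\eta$. For $p>\sqrt\eta$, use the second bound in (5). ∎

Fix $\mu\in(0,1]$ and a code with distortions at most $D_0$. We will find test channels, with distortions no larger than those of the code, such that

$$(1-\mu)I^*(X;\hat X|\hat Y)+\mu I^*(X,Y;\hat X,\hat Y)\le\tfrac1n\big[(1-\mu)H(U|V)+\mu H(U,V)\big].\tag{16}$$

The left side is the value of $R_1+\mu R_2$ at a corner of (4). The right side is at most $(H(U)+\mu H(V))/n$. So (16) and its mirror image prove the theorem, by convexity of $\mathcal R_{BT}$ and compactness of the set of test channels.

**Step 1: Parameters and test channels.** Choose the following, in order.

- A small $\kappa_0>0$, depending only on $P$.
- A number $\mu_0\in(0,\kappa_0]$ such that $e^{-\kappa_0/\mu}\le\kappa_0\mu$ for all $\mu\le\mu_0$.
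- A number $D_0$ so small that $\varepsilon:=1/\ln(1/D_0)\le\kappa_0\mu_0$.

Set $p_0=e^{-\kappa_0/\mu}$ if $\mu\le\mu_0$, and $p_0=1$ otherwise.

By positivity, $P=\vartheta P_XP_Y+(1-\vartheta)P_1$ for some $\vartheta\in(0,1)$ and some law $P_1$. Let $W=\star$ when the first component is used, and $W=(X,Y)$ otherwise. Then $X-W-Y$ is a Markov chain. By (6), conditioning on $W=\star$ changes the law of $(X,Y,U,V,Q)$ by a factor between $c$ and $C$.

Keep the code's estimate $\hat X$. Let $\hat Y_0$ be a most likely value of $Y$ given $O$, and put

$$G=\{\Pr(Y\ne\hat Y_0|O)>p_0\},\qquad \gamma=\Pr\{Y\ne\hat Y_0,\ G\}\ge p_0\Pr(G).$$

Define $\hat Y=Y$ on $G$, and $\hat Y=\hat Y_0$ elsewhere. Its distortion is no larger than that of the code. Note that $\gamma=0$ when $\mu>\mu_0$. By construction and Fano's inequality,

$$\Pr\{Y\ne\hat Y\,|\,O,\hat Y\}\le p_0,\qquad H(\hat Y|O)\le\gamma\ln(e|\mathcal Y|/p_0).\tag{17}$$

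Take $w_1=P_{\hat X|X}$ and $w_2=P_{\hat Y|Y}$. The posteriors $\pi^*_{\hat x}=P_{X|\hat X=\hat x}$ and $\pi^*_{\hat y}=P_{Y|\hat Y=\hat y}$ have error probabilities at most $CD_0$ and $C\min\{D_0,p_0\}$, respectively. All entries of $P^*_{\hat X\hat Y}$ and $K$ are at least $c$. By regularity, the rows $K_y$ of $K$ are at distance at least $c$ from one another.

**Step 2: Local decoders.** Let $\pi_1=P_{X|U,Q}$ and $\pi_2=P_{Y|V,Q}$. Put

$$x_1=\|\pi_1-\pi^*_{\hat X}\|,\quad x_2=\|\pi_2-\pi^*_{\hat Y}\|,\quad A_j=\mathbb Ex_j^2,\quad B=\mathbb E\min\{x_2^2,\,p_0x_2\}.$$

Restricting the remainders to the event $W=\star$ gives

$$\Lambda_1\ge c\,\mathbb ED(\pi_1\|\pi^*_{\hat X}),\qquad \Lambda_2\ge c\,\mathbb E[D(\pi_2\|\pi^*_{\hat Y});G^c].$$

On $G$, we have $x_2\le2(1-\pi_2(Y))+Cp_0$. Given $(U,V,Q)$ and $W=\star$, the law of $Y$ is $\pi_2$. The conditional mean of $1-\pi_2(Y)$ is therefore at most $2(1-\pi_2(\hat Y_0))$, which is twice the conditional error probability of $\hat Y_0$. It follows that $\mathbb E[x_2;G]\le C\gamma$. Lemma 4 now gives

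$$A_1\le C\varepsilon\Lambda_1,\qquad A_2\le C\min\{\varepsilon,\mu/\kappa_0\}\Lambda_2+C\gamma,\qquad B\le C\min\{\varepsilon,p_0\}\Lambda_2+Cp_0\gamma.\tag{18}$$

By the choice of parameters, in both ranges of $\mu$,

$$B+\varepsilon A_2\le C\kappa_0(\mu\Lambda_2+\gamma).\tag{19}$$

Let $S_j$ be a most likely symbol under $\pi_j$. Let $s_1=P_{S_1|X,Q}$ and $s_2=P_{S_2|Y,Q}$, regarded as random channels depending on $Q$. We claim that

$$\Pr\{S_1\ne\hat X\}+\|\mathbb Es_1-w_1\|+\mathbb E\|s_1-w_1\|^2\le CA_1,\tag{20}$$

and likewise for $Y$.

If $S_1\ne\hat X$, then $\pi_1(\hat X)\le1/2$, so $x_1\ge c$. This bounds the first two terms of (20). It also shows that $\mathbb E\zeta^2\le CA_1$, where $\zeta=\mathbb E[\,\|\pi_1-\pi^*_{S_1}\|\mid Q\,]$. By Bayes' rule,

$$P_X(x)\,(s_1-w_1)(\hat x|x)=\big[\Pr\{S_1=\hat x|Q\}-\Pr\{\hat X=\hat x\}\big]\pi^*_{\hat x}(x)+O(\zeta).$$

The left side sums to zero over $\hat x$, and the matrix $(\pi^*_{\hat x}(x))$ is close to the identity. So every bracket is $O(\zeta)$. Thus $\|s_1-w_1\|\le C\zeta$, which proves (20).

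**Step 3: The joint entropy.** Given $(X,Y,Q)$, the symbols $S_1,S_2$ are independent. Expand

$$s_1s_2-w_1w_2=(s_1-w_1)w_2+w_1(s_2-w_2)+(s_1-w_1)(s_2-w_2).$$

Averaging and using (20) gives $\|P_{\hat X\hat Y}-P^*_{\hat X\hat Y}\|\le C(A_1+A_2)$. The pairs $(X,\hat X)$ and $(Y,\hat Y)$ have the same laws as under $P^*$. So the expectation in (7) is within $C(A_1+A_2)$ of $I^*(X,Y;\hat X,\hat Y)$. By (17) and (18),

$$\tfrac\mu nH(U,V)\ge\mu I^*(X,Y;\hat X,\hat Y)+\tfrac12\mu\Lambda_2-C\kappa_0\gamma.\tag{21}$$

**Step 4: The conditional entropy.** Define

$$\Delta_{\hat y}=\|\nu K-\pi^*_{\hat y}K\|,\qquad f(y,\hat y)=D(K_y\|\nu K)-D(K_y\|\pi^*_{\hat y}K).$$

Let $X^\circ$ be a fresh output of $w_1$ with input $X$. If $\hat X$ were replaced by $X^\circ$, the expectation in (8) would equal $I^*(X;\hat X|\hat Y)+\mathbb Ef(Y,\hat Y)$.

We estimate the effect of this replacement. The numerator's contribution is unchanged. For the denominator, put $k=\ln(\nu K)$. By (6) and (20),

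$$\mathbb E[k(\hat X)-k(X^\circ)]=\mathbb E\sum_{\hat x}(s_1-w_1)(\hat x|X)\,k(\hat x)+O(A_1).$$

Replace $k$ by $\ln(\pi^*_{S_2}K)$, which differs from it by at most $C(\Delta_{\hat Y}+\mathbf 1\{S_2\ne\hat Y\})$. Average over $S_2$ given $(X,Y,Q)$, and then replace $s_2$ by $w_2$. What remains is linear in $\mathbb Es_1-w_1$. By Cauchy–Schwarz, (20) and (18), the total effect is at most

$$CA_1+C\sqrt{A_1(\mathbb E\Delta_{\hat Y}^2+A_2)}\le\Lambda_1+C\varepsilon(\mathbb E\Delta_{\hat Y}^2+A_2).$$

Hence

$$\tfrac1nH(U|V)\ge I^*(X;\hat X|\hat Y)+\mathbb Ef(Y,\hat Y)-C\varepsilon(\mathbb E\Delta_{\hat Y}^2+A_2).\tag{22}$$

We next show that

$$\mathbb Ef(Y,\hat Y)\ge c\,\mathbb E\Delta_{\hat Y}^2-CB.\tag{23}$$

For any law $\pi$,

$$\sum_y\pi(y)f(y,\hat y)=D(\pi K\|\nu K)-D(\pi K\|\pi^*_{\hat y}K).\tag{24}$$

These divergences are comparable to squared distances, because the entries of $K$ are at least $c$. For the same reason, $|f(y,\hat y)|\le C\Delta_{\hat y}$. Call $\hat y$ *near* if $\Delta_{\hat y}\le C_1p_0$, where $C_1$ is a large constant depending only on $P$.

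Where $\hat Y$ is not near, apply (24) with $\pi=P_{Y|O,\hat Y}$. By (17), this law is within $Cp_0$ of $\pi^*_{\hat Y}$. So the conditional mean of $f(Y,\hat Y)$ is at least $c\Delta_{\hat Y}^2$.

In the remaining term $\mathbb E[f(Y,\hat Y);\hat Y\text{ near}]$, replace $\hat Y$ by $S_2$ throughout. This costs at most $Cp_0\Pr\{S_2\ne\hat Y\}\le CB$. Now condition on $(V,Q)$, and put $x'=\|\pi_2-\pi^*_{S_2}\|$. If $S_2$ is near, then (24) with $\pi=\pi^*_{S_2}$ gives

$$\sum_y\pi_2(y)f(y,S_2)\ge c\Delta_{S_2}^2-C\Delta_{S_2}x'\ge\tfrac c2\Delta_{S_2}^2-C\min\{x'^2,\,p_0x'\}.$$

Changing $S_2$ back to $\hat Y$ again costs at most $CB$. This proves (23).

Finally, $\mathbb E\Delta_{\hat Y}^2\ge c\gamma$. To see this, assume $\mu\le\mu_0$, since otherwise $\gamma=0$. The vectors $\pi^*_yK$ are at distance at least $c$ from one another. So, given $O$, we have $\Delta_y\ge c/2$ for all symbols $y$ but at most one. On $G$ we have $\hat Y=Y$, and $Y$ avoids any fixed symbol with conditional probability at least $\Pr\{Y\ne\hat Y_0|O\}$.

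Combining this with (19), (22) and (23) yields

$$\tfrac1nH(U|V)\ge I^*(X;\hat X|\hat Y)+c\gamma-C\kappa_0(\mu\Lambda_2+\gamma).\tag{25}$$

**Step 5: Conclusion.** Add $1-\mu$ times (25) to (21). Whenever $\gamma>0$, we have $1-\mu\ge1/2$. The right side of (16) therefore exceeds the left by at least

$$\tfrac12\mu\Lambda_2+\tfrac c2\gamma-C\kappa_0(\mu\Lambda_2+\gamma).$$

This is nonnegative for small $\kappa_0$. None of $\kappa_0,\mu_0,D_0$ depends on $\mu$, $n$ or the code. ∎

## IV. Concluding Remarks

We have solved the two-encoder problem exactly on an open set of Hamming distortions, but not at all distortions. The threshold in Theorem 4 is not explicit, and the binary thresholds have not been optimized. We also have not treated the problem of maximizing $I(b(X^n);b'(Y^n))$ under rate constraints alone; see [22], [23].

One concrete question is left between Theorem 2 and Remark 1. Does (3) remain necessary for all $D_1,D_2\le c\alpha^2$, with $c$ an absolute constant? That would be the correct order at low noise.
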